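\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\ZZ{\mathbb Z}
\def\Hh{\mathcal H}
\def\Kk{\mathcal K}
\def\Mm{\mathcal M}
\def\Oo{\mathcal O}
\def\Ad{\operatorname{Ad}}
\def\id{\operatorname{id}}
\def\ind{\operatorname{ind}}
\def\diag{\operatorname{diag}}
\def\tors{\operatorname{tors}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Symmetries of AF algebras and rational points]{Involutions of dimension groups whose lifting problem is Diophantine}
\author{Claude}
\date{Autonomous unpublished manuscript}

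\begin{document}

\begin{abstract}
Blackadar asked whether involutions of the scaled dimension group of an AF algebra lift to automorphisms of order two. We show that this lifting problem contains the problem of finding rational points on varieties. To each integer polynomial we associate a unital AF algebra with finitely many ideals, and an involution of its $K_0$-group which lifts if and only if the polynomial has a rational zero. For the class of involutions which we construct, deciding whether a lift exists is equivalent to Hilbert's tenth problem over $\QQ$. When there are infinitely many ideals, the existence of a lift is not a Borel condition.
\end{abstract}

\maketitle

\section{Introduction}

An AF algebra is determined by its scaled dimension group, and every automorphism of that group is induced by an automorphism of the algebra \cite{Ell}. The lift comes from an intertwining argument, which gives no control over its order. Blackadar asked in \cite[10.11.3]{Bl} whether an automorphism $\sigma$ with $\sigma^2=\id$ always has a lift $\alpha$ with $\alpha^2=\id$. The question is recorded as open in \cite{BS} and in the discussion of \cite[Question~9.12]{CGSTW}.

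The published results on this problem give sufficient conditions for a lift to exist. Barlak and Szab\'o \cite{BS} construct lifts when the algebra absorbs $M_{2^\infty}$. Zhang \cite{Zh1,Zh2} treats simple algebras for which the involution splits in a suitable way. For Kirchberg algebras in the UCT class, lifts of finite-order automorphisms always exist: this was proved in increasing generality by Benson, Kumjian and Phillips \cite{BKP}, Spielberg \cite{Sp} and Katsura \cite{Kat}. These theorems suggest that for a general AF algebra there should be either no obstruction, or one which can be read off from the dimension group by homological algebra.

Here we show that the lifting problem is instead a problem in Diophantine geometry. Take any system of polynomial equations over $\ZZ$, together with a solution modulo~$2$. We construct an AF algebra and an involution of its dimension group which lifts \emph{if and only if} that solution is the reduction of a rational solution with odd denominators (Theorems~\ref{thm:main} and~\ref{thm:universal}). For a finite system the algebra is unital, it has finitely many ideals, and its $K_0$-group has finite rank. In particular some involutions do not lift, but the equivalence says much more. An algorithm which decided the lifting problem for these finite-rank groups would decide which varieties have rational points, and conversely (Corollary~\ref{cor:H10}). For infinite systems we obtain an unconditional statement: the liftable involutions do not form a Borel set (Corollary~\ref{cor:Borel}). So no countable list of Borel obstructions can characterise them. Our algebras are not simple, and we do not address the problem for simple AF algebras.

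Our strategy has a parallel in the work of Pask, Raeburn, R\o rdam and Sims \cite{PRRS}. They add to a Bratteli diagram a permutation of its edges. This turns the matrix algebras into circle algebras, and produces a second family of integer matrices which computes $K_1$ and is tied to the first by an arithmetic relation. They then realise all data satisfying the relation, and use a classification theorem to recognise the result. Our proof has two similar steps, for an arbitrary symmetry. Here a second family of matrices describes boundary maps for the crossed product by $\ZZ/2\ZZ$. The dimension group remembers these matrices only modulo~$2$, but their product has to vanish over $\ZZ$. To realise them, we use winding numbers on circles which are fixed by the symmetry.

\vskip1em
Section~\ref{sec:prelim} collects the facts we need about AF algebras and crossed products. In Section~\ref{sec:patterns} we associate a dimension group with involution to each \emph{pattern} of vectors and linear relations over $\FF_2$, and state our main theorem: the involution lifts exactly when the pattern lifts to $\ZZ$. We prove necessity in Section~\ref{sec:necessity} and sufficiency in Section~\ref{sec:achieve}. In Section~\ref{sec:equations} we encode polynomial equations in patterns. The encoding is von Staudt's, and its use here follows Mn\"ev \cite{Mn} and Sturmfels \cite{St}, who applied it to the realisation of matroids.

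\section{Preliminaries and notation}\label{sec:prelim}

A \emph{symmetry} of a $C^*$-algebra is an automorphism $\alpha$ with $\alpha^2=\id$. An involution $\sigma$ of $K_0(A)$ \emph{lifts} to $A$ if $\sigma=\alpha_*$ for a symmetry $\alpha$. We write $\Kk$ for the compact operators on $\ell^2(\NN)$, and call an algebra \emph{elementary} if it is isomorphic to $\Kk$ or to a matrix algebra. We write $\Oo$ for the ring of rationals with odd denominator. Note that $\Oo/2\Oo=\FF_2$, and that the units of $\Oo$ are the elements congruent to~$1$.

A \emph{dimension group} is a directed unperforated ordered abelian group with Riesz interpolation. Every countable dimension group is the ordered $K_0$-group of a stable AF algebra \cite{EHS}. Isomorphisms of scaled dimension groups lift to isomorphisms of AF algebras \cite{Ell}. The ideals of an AF algebra correspond to the order ideals of its $K_0$-group, and projections lift from its quotients. An extension of one AF algebra by another is AF \cite{Br}.

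Let $G=\ZZ/2\ZZ$, and let $\alpha$ be a symmetry of $C$. We write $\lambda$ for the unitary multiplier of $C\rtimes_\alpha G$ which implements $\alpha$, and $\hat\alpha$ for the dual symmetry, so that $\hat\alpha(\lambda)=-\lambda$. Put
\[
E_i(C):=K_i(C\rtimes_\alpha G),\qquad s:=\hat\alpha_* .
\]
An equivariant extension gives a six-term exact sequence of the groups $E_i$, and its maps commute with $s$. With $\epsilon=\diag(1,-1)$, the algebra $C\rtimes_\alpha G$ is naturally isomorphic to the fixed-point algebra of $\alpha\otimes\Ad\epsilon$ on $C\otimes M_2$.

If $C_0$ is an invariant full hereditary subalgebra of $C$, then its crossed products by $G$ and by $\ZZ$ are full and hereditary in those of $C$. So the inclusion induces isomorphisms on all the $K$-groups which we consider, and the same holds for invariant ideals and quotients. We use these isomorphisms without comment.

A symmetry of an elementary algebra $Q$ is implemented by a self-adjoint unitary, so $Q\rtimes G\cong Q\oplus Q$. Thus $E_1(Q)=0$ and $E_0(Q)=\ZZ^2$, and $s$ interchanges the two coordinates.

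\section{Patterns and their dimension groups}\label{sec:patterns}

\begin{dfn}\label{dfn:pattern}
A \emph{pattern} $\Pi$ consists of an integer $n\ge1$, nonempty countable sets $Y$ and $X$, a nonzero vector $\bar a_y\in\FF_2^n$ for each $y\in Y$, and, for each $x\in X$, a nonempty finite set $Y_x\subset Y$ and scalars $\bar b_{yx}\in\FF_2$ $(y\in Y_x)$ such that
\[
\textstyle\sum_{y\in Y_x}\bar b_{yx}\bar a_y=0 .
\]
We require that for each $y$ there is some $x$ with $y\in Y_x$ and $\bar b_{yx}=1$. The pattern is \emph{finite} if $X$ and $Y$ are. A \emph{solution} of $\Pi$ consists of vectors $a_y\in\ZZ^n$ and integers $b_{yx}$ $(y\in Y_x)$ which reduce to $\bar a_y$ and $\bar b_{yx}$, and satisfy $\sum_{y\in Y_x}b_{yx}a_y=0$ for every $x$.
\end{dfn}

A pattern which has a solution with entries in $\Oo$ has one with entries in $\ZZ$. Indeed, we can multiply each $a_y$ by an odd integer and divide the $b_{yx}$ by the same integer, and then multiply each relation by an odd integer.

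Fix a pattern $\Pi$. Let $\Omega:=\{1,\dots,n\}\sqcup Y\sqcup X$, with the partial order generated by $i<y$ for all $i\le n$ and $y\in Y$, and $y<x$ for $y\in Y_x$. A subset $U$ is a \emph{lower set} if $\omega'<\omega\in U$ implies $\omega'\in U$. The sets $[\omega]:=\{\omega':\omega'\le\omega\}$ and $(\omega):=[\omega]\setminus\{\omega\}$ are finite lower sets. Define
\[
L_i:=\ZZ e_i,\qquad L_y:=\ZZ[\tfrac13]d_y\oplus\ZZ f_y,\qquad L_x:=\ZZ h_x .
\]
We give $L_i$ and $L_x$ their usual orders, and declare that $rd_y+kf_y>0$ if and only if $r>0$. Each $L_\omega$ is a simple dimension group. Let $L:=\bigoplus_{\omega\in\Omega}L_\omega$, and order it lexicographically:
\begin{equation}\label{eq:lex}
m\ge0\iff m_\omega\ge0\text{ for every $\omega$ such that $m_{\omega'}=0$ for all $\omega'>\omega$.}
\end{equation}
For a lower set $U$, put $L(U):=\bigoplus_{\omega\in U}L_\omega$.

Let $\hat a_{iy},\hat b_{yx}\in\{0,1\}$ be the integers which represent the entries of the pattern. Then $c_x:=\frac12\sum_i\sum_{y\in Y_x}\hat a_{iy}\hat b_{yx}e_i$ belongs to $L$. Define $\sigma:L\to L$ to be the identity on each $L_i$ and each $\ZZ[\frac13]d_y$, and set
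\begin{equation}\label{eq:sigma}\textstyle
\sigma f_y=-f_y+\sum_i\hat a_{iy}e_i,\qquad
\sigma h_x=h_x+\sum_{y\in Y_x}\hat b_{yx}f_y-c_x .
\end{equation}

\begin{prop}\label{prp:dimgp}
The group $L$ is a dimension group, and its order ideals are the subgroups $L(U)$. The map $\sigma$ is an order automorphism with $\sigma^2=\id$, and it leaves each $L(U)$ invariant. If $\Pi$ is finite, then $u_\Pi:=\sum_x(h_x+\sigma h_x)$ is a $\sigma$-invariant order unit.
\end{prop}
\begin{proof}
Let $U(m)$ be the finite lower set generated by the support of $m$. Then $m\ge0$ if and only if $m_\omega>0$ at each maximal point of $U(m)$. If $m,m'\ge0$ and $\omega$ is maximal in $U(m)\cup U(m')$, then $(m+m')_\omega>0$. Hence $m+m'\ge0$ and $U(m+m')=U(m)\cup U(m')$. So we have a proper cone, and each $L(U)$ is convex. Since the $L_\omega$ are simple, a positive element $m$ is an order unit for $L(U(m))$. Every finite lower set is $U(m)$ for some $m\ge0$. It follows that each $L(U)$ is directed, and that there are no other order ideals. The group $L$ is unperforated because the $L_\omega$ are.

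For interpolation, suppose that $m^j\le m'^k$ for $j,k\in\{1,2\}$. Let $U$ be a finite lower set containing the four supports. We put $z_\omega=0$ off $U$, and choose $z_\omega$ for $\omega\in U$ working downwards. At $\omega$, consider those $m^j$ and those $m'^k$ which agree with $z$ at every point above $\omega$. By~\eqref{eq:lex}, these satisfy $m^j_\omega\le m'^k_\omega$. Since $L_\omega$ is directed and has interpolation, we can choose $z_\omega$ above all these $m^j_\omega$ and below all these $m'^k_\omega$. Then~\eqref{eq:lex} gives $m^j\le z\le m'^k$ for all $j,k$.

Substitution in~\eqref{eq:sigma} shows that $\sigma^2=\id$. We have $\sigma L_\omega\subset L([\omega])$, and the induced map on $L([\omega])/L((\omega))=L_\omega$ is an order automorphism. So $\sigma$ preserves each $L(U)$ and the positive cone. Finally, $u_\Pi$ is strictly positive at each point of $X$, and these are the maximal points of $\Omega$.
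\end{proof}

Let $A_\Pi$ be the stable AF algebra with dimension group $L$. For finite $\Pi$, let $A^1_\Pi$ be the unital AF algebra with invariant $(L,L^+,u_\Pi)$. The next two sections are devoted to the following theorem.

\begin{theorem}\label{thm:main}
Let $\Pi$ be a pattern.
\begin{itemize}
\item[(1)] If $\sigma$ lifts to some AF algebra with ordered $K_0$-group $L$, then $\Pi$ has a solution.
\item[(2)] If $\Pi$ has a solution, then $\sigma$ lifts to $A_\Pi$. If in addition $\Pi$ is finite, then $\sigma$ lifts to $A_\Pi^1$.
\end{itemize}
\end{theorem}

\section{The $K$-theory of a symmetry}\label{sec:necessity}

In this section we prove Theorem~\ref{thm:main}(1). For a symmetry $\alpha$ of an AF algebra $C$, the Pimsner--Voiculescu sequence shows that the inclusion of $C$ induces an isomorphism
\[
K_0(C)/(1-\alpha_*)K_0(C)\cong K_0(C\rtimes_\alpha\ZZ).
\]
We denote the torsion subgroup of this group by $H(C)$. It depends only on $\alpha_*$. When $\alpha$ permutes the vertices and edges of a Bratteli diagram, we are in the setting of \cite[Section~4]{PRRS}, and $H(C)=0$. In general, $H(C)$ controls $E_1(C)$ modulo~$2$. The next lemma combines standard exact sequences (see \cite[Sections~10.3--10.7]{Bl}).

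\begin{lemma}\label{lem:kappa}
Let $\alpha$ be a symmetry of an AF algebra $C$. Then $s=-1$ on $E_1(C)$. There is a natural homomorphism $\kappa:E_1(C)\to H(C)$ which induces an exact sequence
\begin{equation}\label{eq:kappa}
0\to E_1(C)/2E_1(C)\to H(C)\to\tors\big(E_0(C)^s\big)\to0,
\end{equation}
where $E_0(C)^s$ is the subgroup fixed by $s$.
\end{lemma}
\begin{proof}
The homomorphism $z\mapsto\diag(z,\hat\alpha(z))$ from $C\rtimes G$ to $M_2(C\rtimes G)$ induces $1+s$. Conjugating it by $2^{-1/2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and then by $\diag(1,\lambda)$ gives
\[
z_0+z_1\lambda\mapsto\begin{pmatrix}z_0&z_1\\ \alpha(z_1)&\alpha(z_0)\end{pmatrix},
\]
which takes values in $M_2(C)$. Since $K_1(C)=0$, we have $1+s=0$ on $E_1(C)$.

Let $W$ be the unitary which implements $\alpha$ in $C\rtimes\ZZ$. The map which sends $zW^k$ to the function $t\mapsto e^{\pi ikt}z\lambda^k$ on $[0,1]$ identifies $C\rtimes\ZZ$ with the mapping torus of $\hat\alpha$. The mapping torus contains the suspension of $C\rtimes G$ as an ideal, and the inclusion induces natural maps $\iota:E_{1-j}(C)\to K_j(C\rtimes\ZZ)$. The boundary maps are $\pm(1-s)$, so we have exact sequences
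\begin{equation}\label{eq:torus}
0\to E_{1-j}(C)/(1-s)E_{1-j}(C)\overset{\iota}{\to}K_j(C\rtimes\ZZ)\to E_j(C)^s\to0 .
\end{equation}
For $j=0$ the first term is $E_1(C)/2E_1(C)$. This is a torsion group, so the sequence remains exact when we pass to torsion subgroups. Take $\kappa=\iota$.
\end{proof}

Consider an equivariant extension $0\to Q\to C\to B\to0$ of AF algebras with $Q$ elementary. The boundary map $\partial:E_1(B)\to E_0(Q)=\ZZ^2$ commutes with $s$. By Lemma~\ref{lem:kappa} it therefore has the form
\[
\partial\xi=(\ind\xi,-\ind\xi)
\]
for a homomorphism $\ind:E_1(B)\to\ZZ$. The sign of $\ind$ depends on how we order the two summands of $Q\rtimes G$. The next two lemmas compute boundary maps modulo~$2$ from the action on $K_0$.

\begin{lemma}\label{lem:bottom}
In the situation just described, suppose that $H(B)=\FF_2$ and that $\kappa:E_1(B)\to H(B)$ is surjective. If $H(C)=0$, then $\ind\xi\equiv\kappa(\xi)\pmod2$ for all $\xi$. If $H(C)\ne0$, then $\ind\xi$ is even for all $\xi$.
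\end{lemma}
\begin{proof}
Let $m\ZZ$ be the range of $\ind$, where $m\ge0$. By~\eqref{eq:kappa}, $\kappa$ is the only nonzero homomorphism from $E_1(B)$ to $\FF_2$. So it suffices to show that $m$ is odd if and only if $H(C)=0$. The six-term sequence gives $E_1(C)=\ker(\ind)$ and an exact sequence
\[
0\to\ZZ^2/\ZZ(m,-m)\to E_0(C)\to E_0(B).
\]
If $m=0$, then $E_1(C)\cong E_1(B)$, and~\eqref{eq:kappa} gives $H(C)\ne0$. If $m$ is even and positive, then $(m/2,-m/2)$ represents an element of order two in $E_0(C)^s$, and again $H(C)\ne0$.

Suppose that $m$ is odd. Then $E_1(B)\cong E_1(C)\oplus\ZZ$, so $E_1(C)/2E_1(C)=0$. Since $\kappa$ is surjective, $E_0(B)^s$ is torsion-free. Hence every torsion element of $E_0(C)^s$ lies in the torsion subgroup of $\ZZ^2/\ZZ(m,-m)$. That subgroup has odd order and $s$ acts on it as $-1$, so it contains no nonzero fixed element. Now~\eqref{eq:kappa} gives $H(C)=0$.
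\end{proof}

\begin{lemma}\label{lem:top}
Let $0\to B\to C\to Q\to0$ be an equivariant extension of AF algebras with $Q$ elementary, and let $\partial:E_0(Q)\to E_1(B)$ be the boundary map. Suppose that $h\in K_0(C)$ maps to a generator of $K_0(Q)$. Then $\kappa(\partial E_0(Q))$ is the subgroup of $H(B)$ generated by the class of $(\alpha_*-1)h$.
\end{lemma}
\begin{proof}
Since $E_1(Q)=0$, the map $\iota:E_0(Q)\to K_1(Q\rtimes\ZZ)$ in~\eqref{eq:torus} is surjective. By naturality, the maps $\iota$ commute with boundary maps up to sign. So $\kappa(\partial E_0(Q))$ is the range of the boundary map $K_1(Q\rtimes\ZZ)\to K_0(B\rtimes\ZZ)$. By exactness, this is the kernel of
\[
K_0(B)/(1-\alpha_*)K_0(B)\to K_0(C)/(1-\alpha_*)K_0(C).
\]
The result follows because $K_0(C)=K_0(B)\oplus\ZZ h$ and $(1-\alpha_*)h\in K_0(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $\alpha$ be a symmetry of an AF algebra $A$ with $K_0(A)=L$ and $\alpha_*=\sigma$. For a lower set $U$, let $A(U)$ be the ideal corresponding to $L(U)$. It is invariant because $L(U)$ is. Put $I:=A(\{1,\dots,n\})$ and
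\[
B_y:=A([y])/I,\qquad Q_x:=A([x])/A((x)).
\]
An AF algebra with dimension group $\ZZ$ is elementary. So each $Q_x$ is elementary, and $I$ is a direct sum of $n$ elementary algebras. We have $A((x))/I=\bigoplus_{y\in Y_x}B_y$. By~\eqref{eq:sigma}, $H(B_y)=\FF_2$ is generated by the class of $f_y$.

We apply Lemma~\ref{lem:top} to the extension $A([x])/I$ of $Q_x$. It gives $\eta\in E_0(Q_x)$ whose boundary $(\xi_{yx})_{y\in Y_x}\in\bigoplus_{y\in Y_x}E_1(B_y)$ satisfies
\begin{equation}\label{eq:b}
\kappa(\xi_{yx})=\bar b_{yx}.
\end{equation}
By the requirement in Definition~\ref{dfn:pattern}, it follows that $\kappa:E_1(B_y)\to\FF_2$ is surjective for every $y$.

The extension $A([y])$ of $B_y$ by $I$ has an index map $\ind_y:E_1(B_y)\to\ZZ^n$. Its $i$th coordinate is the index map for the quotient $C$ of $A([y])$ by the other $n-1$ summands of $I$. For this algebra,
\begin{equation}\label{eq:coinv}
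K_0(C)/(1-\alpha_*)K_0(C)\cong\ZZ[\tfrac13]\oplus\frac{\ZZ e_i\oplus\ZZ f_y}{\ZZ(2f_y-\hat a_{iy}e_i)},
\end{equation}
which is torsion-free if and only if $\hat a_{iy}$ is odd. So Lemma~\ref{lem:bottom} gives
\begin{equation}\label{eq:a}
\ind_y\xi\equiv\kappa(\xi)\bar a_y\pmod2\qquad\text{for all }\xi\in E_1(B_y).
\end{equation}

The range of $\ind_y$ is a free abelian group. It is nonzero by~\eqref{eq:a}, and has rank at most one because $E_1(B_y)/2E_1(B_y)\cong\FF_2$. Let $a_y\in\ZZ^n$ be a generator. By~\eqref{eq:a}, $a_y$ reduces to $\bar a_y$. Define integers $b_{yx}$ by $\ind_y\xi_{yx}=b_{yx}a_y$. Since $\bar a_y\neq0$, \eqref{eq:b} and~\eqref{eq:a} show that $b_{yx}$ reduces to $\bar b_{yx}$.

Finally, $(\xi_{yx})_y$ is the image of an element of $E_1(A((x)))$, namely the boundary of $\eta$ for the extension $A([x])$ of $Q_x$. So its boundary in $E_0(I)$ vanishes. This says that $\sum_{y\in Y_x}b_{yx}a_y=0$.
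\end{proof}

\section{Achievability of solutions}\label{sec:achieve}

In this section we prove Theorem~\ref{thm:main}(2). We first build a simple AF algebra $D$ whose symmetry fixes a circle at every stage of an inductive limit. Toeplitz extensions over these circles realise the vectors $a_y$, and projections in corona algebras realise the relations $b_{yx}$. We then show that the resulting dimension group with involution depends only on the pattern.

The algebra $D$ is of the kind studied by Goodearl \cite{Goo}. The idea of writing an AF algebra as a limit of non-AF blocks in order to exhibit a symmetry is Blackadar's \cite{Bl2}, and the existence of a symmetry with the $K$-theory in Lemma~\ref{lem:D} is a case of Zhang's theorem \cite{Zh1}. We need the explicit model.

View $S^2$ as a subset of $\CC\times\RR$, and let $\rho(z,t):=(z,-t)$. The fixed set of $\rho$ is the equator $\TT$. Choose a sequence $(p_k)_{k\ge0}$ in $S^2$ all of whose tails are dense. Let $D_k:=C(S^2)\otimes M_3^{\otimes k}$, and let $D$ be the limit under the maps
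\[
\phi_k:D_k\to D_k\otimes M_3=D_{k+1},\qquad\phi_k(f)=\diag\big(f,f(p_k),f(\rho p_k)\big).
\]
Let $v\in M_3$ be the permutation matrix which fixes the first basis vector $\delta$ and interchanges the other two. The symmetries $f\mapsto v^{\otimes k}(f\circ\rho)v^{\otimes k}$ are intertwined by the $\phi_k$, so they define a symmetry $\beta$ of $D$. The constant functions generate an invariant subalgebra $D^0\cong M_{3^\infty}$.

\begin{lemma}\label{lem:D}
The algebra $D$ is a simple AF algebra. We have $K_0(D)=\ZZ[\frac13]\oplus\ZZ$, ordered like $L_y$. The first summand is the image of $K_0(D^0)$, and $\beta_*(r,m)=(r,-m)$.
\end{lemma}
\begin{proof}
A nonzero element of $D_k$ is nonzero at some $p_l$ with $l\ge k$, so its image in $D_{l+1}$ vanishes nowhere. Hence $D$ is simple. The map $D_k\to D_l$ consists of one copy of the identity and $3^{l-k}-1$ point evaluations. So the restrictions to $D_k$ of two tracial states on $D$ differ in norm by at most $2\cdot3^{k-l}$, and $D$ has a unique trace. By \cite{BDR}, a simple unital limit of this kind over spaces of bounded dimension has real rank zero if its projections separate traces. Thus $D$ has real rank zero.

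We identify $K_0(D_k)$ with $\ZZ^2$ using the rank and the Chern number. The nonzero positive elements are those of positive rank, $\phi_k$ induces $(r,m)\mapsto(3r,m)$, and $\rho$ changes the sign of $m$. This gives the assertions about $K_0(D)$. Also $K_1(D)=0$, so $D$ has the invariant $(K_0,K_0^+,[1],K_1)$ of a simple AF algebra. This invariant classifies the simple unital real-rank-zero limits of direct sums of matrix algebras over finite complexes of dimension at most three \cite{EG}. Hence $D$ is AF.
\end{proof}

The function
\[
Z(z,t):=\begin{pmatrix}z&t\\-t&\bar z\end{pmatrix}
\]
is a unitary in $D_0\otimes M_2$ which is fixed by $\beta\otimes\Ad\epsilon$. Let $\xi\in E_1(D)$ be its class.

\begin{lemma}\label{lem:Toeplitz}
For each $m\in\ZZ$ there are a separable infinite-dimensional Hilbert space $\Hh(m)$, a self-adjoint unitary $V$ on it, and a unital completely positive map $T_m:D\to B(\Hh(m))$ such that
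\begin{itemize}
\item[(1)] $T_m\circ\beta=\Ad V\circ T_m$;
\item[(2)] $T_m$ is multiplicative on $D^0$, and is multiplicative modulo the compact operators on $D$; and
\item[(3)] the restrictions of $(T_m\otimes\id)(Z)$ to the $+1$ and $-1$ eigenspaces of $V\otimes\epsilon$ have Fredholm indices $m$ and $-m$.
\end{itemize}
Moreover, $\kappa(\xi)$ is the nonzero element of $H(D)=\FF_2$.
\end{lemma}
\begin{proof}
Let $D_k$ act on $\Hh_k:=L^2(\TT)\otimes(\CC^3)^{\otimes k}$ by restriction to the equator followed by multiplication. The isometries $\Hh_k\to\Hh_{k+1}$ given by $\zeta\mapsto\zeta\otimes\delta$ are compatible with the $\phi_k$. So we obtain a unital representation $\pi$ of $D$ on $\Hh:=\overline{\bigcup_k\Hh_k}$. The operators $1\otimes v^{\otimes k}$ define a self-adjoint unitary on $\Hh$, and it implements $\beta$ because $\rho$ fixes $\TT$.

Let $P$ be the projection on $\Hh$ which acts as the Hardy projection in the factor $L^2(\TT)$. It commutes with this unitary and with $\pi(D^0)$. For $f\in D_k$, the operator $\pi(f)$ acts by a constant matrix on each $\Hh_{l+1}\ominus\Hh_l$ with $l\ge k$. So $[P,\pi(f)]$ is supported on $\Hh_k$, where it is compact.

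Write $m=m_+-m_-$ with $m_\pm\ge1$. Let $\Hh(m)$ be the direct sum of $m_+$ copies of $(1-P)\Hh$ and $m_-$ copies of $P\Hh$. Let $T_m$ and $V$ be the direct sums of the compressions. Then (1) and~(2) hold. On $(\Hh\ominus\Hh_0)\otimes\CC^2$, the unitary $Z$ commutes with $P$, and so contributes nothing to the index. On $\Hh_0\otimes\CC^2$ it acts as $\diag(z,\bar z)$, and $V\otimes\epsilon$ acts as $\epsilon$. The compressions of $z$ to $(1-P)\Hh_0$ and $P\Hh_0$ have indices $1$ and $-1$. This proves~(3).

For the extension of $D$ by the compact operators defined by $T_m$, (3) says that $\ind\xi=m$. Taking $m=1$ shows that $\xi\notin2E_1(D)$. So $\kappa(\xi)\ne0$ by Lemma~\ref{lem:kappa}.
\end{proof}

Now fix a solution $(a,b)$ of $\Pi$. We construct the algebra in two steps.

For $i\le n$, let $\Hh^i:=\bigoplus_{y\in Y}\Hh(a_{iy})$, and let $I:=\bigoplus_i\Kk(\Hh^i)$. Define a map from the $c_0$-direct sum $\bigoplus_YD$ to $\bigoplus_iB(\Hh^i)$ by
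\[
\textstyle T\big((g_y)_y\big):=\big(\bigoplus_yT_{a_{iy}}(g_y)\big)_{i=1}^n .
\]
Modulo $I$ this is a homomorphism, and it is injective because $D$ is simple and the $\Hh(m)$ are infinite-dimensional. So $J:=I+T(\bigoplus_YD)$ is an extension of $\bigoplus_YD$ by $I$, and is AF. The unitaries $V$ implement a symmetry of $J$ which covers $\bigoplus\beta$. The copy of $\xi$ in the $y$th summand has index $a_y\in\ZZ^n$.

Let $J_x\subset J$ be the preimage of $\bigoplus_{Y_x}D$. The element $(b_{yx}\xi)_{y\in Y_x}$ of $E_1(J_x/I)$ has index $\sum_yb_{yx}a_y=0$. Hence it is the image of some $\eta_x\in E_1(J_x)$. This is the only place where we use the equations $\sum_yb_{yx}a_y=0$.

For the second step, give $M_2\otimes\Kk$ the symmetry $\Ad\epsilon\otimes\id$. Put $\tilde J:=J\otimes M_2\otimes\Kk$ and $\tilde J_x:=J_x\otimes M_2\otimes\Kk$, and let $F_x$ be the fixed-point algebra of $\tilde J_x$. Let $e:=(1+\lambda)/2$. The map $z\mapsto ze$ identifies $F_x$ with the corner of $\tilde J_x\rtimes G$ determined by $e$. This corner is full, because $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in M_2$ conjugates $e$ to $1-e$. So we can regard $\eta_x$ as an element of $K_1(F_x)$.

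Since $F_x$ is stable, the exponential map $K_0(\Mm(F_x)/F_x)\to K_1(F_x)$ is an isomorphism \cite[Section~12.2]{Bl}. The unit of this corona algebra is properly infinite and has class zero, so every element of its $K_0$-group is the class of a projection in the algebra itself. Choose a self-adjoint $t'_x\in\Mm(F_x)$ whose image is a projection with exponential $\eta_x$. Choose isometries $r_1,r_2\in\Mm(\Kk)$ with $r_1r_1^*+r_2r_2^*=1$, and put
\[
t_x:=r_1t'_xr_1^*+r_2r_2^* .
\]
The image of $t_x$ is a nonzero projection, and its exponential is again $\eta_x$. Since $F_x$ contains an approximate identity for $\tilde J_x$, we can view $t_x$ as an invariant multiplier of $\tilde J_x$.

Let $\{\theta_{xx'}\}$ be the matrix units of $\Kk(\ell^2(X))$, and let $J'$ be the closed span of the spaces $(\tilde J_x\cap\tilde J_{x'})\otimes\theta_{xx'}$. This is an invariant hereditary subalgebra of $\tilde J\otimes\Kk(\ell^2(X))$, and it is full because $\bigcup_xY_x=Y$. The $t_x\otimes\theta_{xx}$ are mutually orthogonal invariant multipliers of $J'$. Define
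\[
A:=C^*\big(J',\ \{t_x\otimes\theta_{xx}:x\in X\}\big)\subset\Mm(J').
\]
Then $A/J'\cong c_0(X)$, so $A$ is AF. The symmetry of $J'$ extends to a symmetry $\alpha$ of $A$.

Let $A([i])$, $A([y])$ and $A((x))$ be the ideals of $J'$ which correspond to the following ideals of $J$, respectively: $\Kk(\Hh^i)$, the preimage of the $y$th copy of $D$, and $J_x$. Since $(t_x\otimes\theta_{xx})J'\subset A((x))$, the subalgebra $A([x]):=A((x))+\CC(t_x\otimes\theta_{xx})$ is an ideal of $A$. For a lower set $U$, let $A(U)$ be the closed span of the $A([\omega])$ with $\omega\in U$. If $\omega$ is maximal in $U$, then $A(U)/A(U\setminus\{\omega\})=A([\omega])/A((\omega))$ is elementary or Morita equivalent to $D$, and its dimension group is $L_\omega$.

\begin{lemma}\label{lem:module}
There is a group isomorphism $K_0(A)\cong L$ which carries $\alpha_*$ to $\sigma$ and each $K_0(A(U))$ onto $L(U)$, and induces the identity on each $L_\omega$.
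\end{lemma}
\begin{proof}
Let $e_i$ be the class of a minimal projection in $\Kk(\Hh^i)$. On the $y$th copy of $D^0$, the map $T$ is an equivariant homomorphism. It gives a subgroup $\ZZ[\frac13]d_y$ of $K_0(A([y]))$ which lifts the first summand of $L_y$, and which $\alpha_*$ fixes pointwise. Choose $f_y\in K_0(A([y]))$ and $h_x\in K_0(A([x]))$ which lift the corresponding generators of $L_y$ and $L_x$. Any such choice gives an isomorphism with all the stated properties except perhaps the first. We adjust $f_y$ and $h_x$ so that~\eqref{eq:sigma} holds.

We have $\alpha_*f_y=-f_y+\sum_ia'_{iy}e_i$ for some integers $a'_{iy}$. Let $C$ be the subquotient of $J$ which is an extension of the $y$th copy of $D$ by $\Kk(\Hh^i)$. As in~\eqref{eq:coinv}, $H(C)=0$ if and only if $a'_{iy}$ is odd. Since $\kappa(\xi)=1$ and $\ind\xi=a_{iy}$, Lemma~\ref{lem:bottom} shows that $a'_{iy}\equiv a_{iy}\pmod2$. Adding $e_i$ to $f_y$ increases $a'_{iy}$ by~$2$, so we can arrange that $a'_{iy}=\hat a_{iy}$.

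The element $(\alpha_*-1)h_x$ lies in $K_0(A((x)))$ and is negated by $\alpha_*$. So modulo $K_0(I)$ it has the form $\sum_{y\in Y_x}b'_{yx}f_y$. The group $E_0(\CC)$ is generated by $[e]$ and $s[e]$. By the choice of $t_x$, their boundaries for the extension $0\to A((x))\to A([x])\to\CC\to0$ are $\eta_x$ and $-\eta_x$. We factor out $A(\{1,\dots,n\})$ and apply Lemma~\ref{lem:top}. It shows that $(b'_{yx})_y$ and $(\kappa(b_{yx}\xi))_y=(\bar b_{yx})_y$ generate the same subgroup of $\FF_2^{Y_x}$. Hence $b'_{yx}$ reduces to $\bar b_{yx}$. Adding $f_y$ to $h_x$ decreases $b'_{yx}$ by~$2$, so we can arrange that $b'_{yx}=\hat b_{yx}$.

Now $\alpha_*h_x=h_x+\sum_y\hat b_{yx}f_y-c$ for some $c\in K_0(I)$, and $\alpha_*^2h_x=h_x$ forces $c=c_x$.
\end{proof}

\begin{lemma}\label{lem:order}
The isomorphism of Lemma~\ref{lem:module} is an order isomorphism.
\end{lemma}
\begin{proof}
In this proof, inequalities in $L$ refer to the order coming from $A$. We first find, for each $\omega$, a positive element $q_\omega\in L([\omega])$ which dominates every element of $L((\omega))$. For $\omega=i$, take $e_i$. For $\omega=y$, take $d_y$, which is represented by a projection of infinite rank on each $\Hh^i$. For $\omega=x$, note that $\tilde J_x+\CC t'_x$ is AF, so there is a projection $q\in t'_x+\tilde J_x$. Then $r_1qr_1^*+r_2r_2^*$ is a projection in $t_x+\tilde J_x$, and it dominates $r_2pr_2^*$ for every projection $p\in\tilde J_x$. Since $\tilde J_x$ is stable, we can take its class for $q_x$.

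Next suppose that $m\in L([\omega])$ has strictly positive image in $L_\omega$. Since $L_\omega$ is simple, there exists $k\ge1$ such that $km-q_\omega$ has positive image in $L_\omega$. Positive elements lift, so $km-q_\omega=m'+m''$ with $m'\ge0$ and $m''\in L((\omega))$. Then $km=m'+(q_\omega+m'')\ge0$. Since $K_0(A)$ is unperforated, $m\ge0$.

Every element of the cone~\eqref{eq:lex} is a sum of elements of this kind, one for each maximal point of its support. So it is positive in $K_0(A)$. Conversely, suppose that $m$ is positive in $K_0(A)$ and that $\omega$ is maximal in $U=U(m)$. Then $m$ is positive in $K_0(A(U))$, so its image $m_\omega$ in $K_0(A(U)/A(U\setminus\{\omega\}))$ is positive. Thus $m$ satisfies~\eqref{eq:lex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Elliott's theorem, the isomorphism of Lemmas \ref{lem:module} and~\ref{lem:order} is induced by an isomorphism $A\otimes\Kk\cong A_\Pi$. It carries $\alpha\otimes\id$ to a symmetry $\gamma$ which lifts $\sigma$.

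Suppose that $\Pi$ is finite, and choose a projection $q\in A_\Pi$ with class $\sum_xh_x$. The projection $\diag(q,\gamma(q))\in A_\Pi\otimes M_2$ has class $u_\Pi$, and is fixed by $\gamma\otimes\Ad\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The corner it determines is full and invariant, and Elliott's theorem identifies it with $A^1_\Pi$. So $\sigma$ lifts to $A^1_\Pi$.
\end{proof}

\begin{example}[The Fano plane]
Let $Y$ be the set of nonzero vectors in $\FF_2^3$, with $\bar a_y=y$. Let $X$ be the set of seven triples with sum zero, with $Y_x=x$ and all $\bar b_{yx}=1$. Suppose that there is a solution. After a rational change of basis, the lifts of $100$, $010$, $001$ and $111$ are multiples of $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(1,1,1)$. Six of the relations force the other three vectors to be nonzero multiples of $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$. These are independent, which contradicts the seventh relation. So $A^1_\Pi$ is a unital AF algebra with $17$ primitive ideals and a $K_0$-group of rank $24$, and $\sigma$ does not lift.
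\end{example}

\section{Polynomial equations and the lifting problem}\label{sec:equations}

By a \emph{system} we mean a countable family $\Sigma$ of conditions of the form $f=0$ or $g\ne0$, where $f$ and $g$ are integer polynomials in countably many variables $t_j$, together with residues $\bar t_j\in\FF_2$ at which all the polynomials $f$ vanish. A \emph{solution} of $\Sigma$ is a family of elements $t_j\in\Oo$ which have these residues and satisfy all the conditions. The system is \emph{finite} if there are finitely many variables and conditions.

\begin{theorem}\label{thm:universal}
For every system $\Sigma$ there is a pattern $\Pi(\Sigma)$ with $n=3$ such that $\sigma$ lifts to $A_{\Pi(\Sigma)}$ if and only if $\Sigma$ has a solution. If $\Sigma$ is finite, then $\Pi(\Sigma)$ is finite and can be computed from $\Sigma$, and the same equivalence holds for $A^1_{\Pi(\Sigma)}$.
\end{theorem}
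\begin{proof}
By Theorem~\ref{thm:main}, we need a pattern which has a solution over $\Oo$ exactly when $\Sigma$ has a solution.

We first remove the inequations. Replace each condition $g\ne0$ by the equation
\[
gw=1+z_1^2+z_2^2+z_3^2+z_4^2
\]
in five new variables, with residues $\bar w=\bar z_4=0$ and $\bar z_1=\bar z_2=\bar z_3=1$. This equation holds modulo~$2$, and any rational solution has $g\neq0$. Conversely, if $g\ne0$, we can choose an even integer $w$ so that $gw$ is a positive multiple of~$8$. Then $gw-1$ is a sum of four integer squares, and exactly three of them are odd because $gw-1\equiv3\pmod4$.

Next we adjoin a distinguished variable $t_\ast$, which is required to equal~$1$. For each equation we introduce variables for the intermediate sums and products, with the residues forced by the given ones. We may then suppose that every equation has the form $t_j=t_kt_l$ or $t_j=t_k+t_l$. We also include the equations $t_j=t_jt_\ast$ and $t_j=t_\ast t_j$ for all $j$.

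Let $Y$ consist of labels for the following vectors: the standard basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$; the vectors
\[
P_j=(t_j,0,1),\qquad Q_j=(0,t_j,1),\qquad R_j=(t_j,-1,0)
\]
for each variable; and a vector $S=(t_k,t_l,1)$ for each equation $t_j=t_k+t_l$. Let $X$ consist of the relations
\begin{gather}
P_j-t_j\varepsilon_1-\varepsilon_3=0,\quad Q_j-t_j\varepsilon_2-\varepsilon_3=0,\quad R_j-t_j\varepsilon_1+\varepsilon_2=0,\label{eq:r1}\\
P_j-Q_k-t_kR_l=0,\label{eq:r2}\\
S-P_k-t_l\varepsilon_2=0,\quad S-Q_l-t_k\varepsilon_1=0,\quad P_j-S-t_lR_\ast=0.\label{eq:r3}
\end{gather}
Here we take~\eqref{eq:r1} for each variable, \eqref{eq:r2} for each equation $t_j=t_kt_l$, and~\eqref{eq:r3} for each equation $t_j=t_k+t_l$. In each case $Y_x$ is the set of three labels which appear. The relations hold in any commutative ring in which the equations hold. Substituting the residues therefore gives a pattern: all the vectors are nonzero, and each has coefficient~$1$ in some relation (for $\varepsilon_1$, use the relation for $P_\ast$). Substituting a solution of $\Sigma$ gives a solution of this pattern over $\Oo$.

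Conversely, take a solution of the pattern over $\Oo$, and denote its vectors by their labels. We are free to multiply vectors by units, adjusting the coefficients accordingly, and to apply a matrix which is congruent to the identity. So we may suppose that the $\varepsilon_i$ are the standard basis. The first coefficient in each relation is a unit, so the first vector lies in the $\Oo$-span of the other two. By~\eqref{eq:r1}, we can rescale so that
\[
P_j=(p_j,0,1),\qquad Q_j=(0,q_j,1),\qquad R_j=(r_j,-1,0),
\]
where $p_j$, $q_j$ and $r_j$ have residue $\bar t_j$. Rescaling the first two coordinates, we may also suppose that $p_\ast=q_\ast=1$.

Comparing coordinates in~\eqref{eq:r2} gives $p_j=q_kr_l$. The equations involving $t_\ast$ now give $r_\ast=1$, and then $p_j=q_j=r_j$ for all $j$. So the $p_j$ satisfy the multiplicative equations. For an additive equation, rescale $S$ to have last coordinate~$1$. The first two relations in~\eqref{eq:r3} give $S=(p_k,p_l,1)$, and the third gives $p_j=p_k+p_l$. Thus $(p_j)$ is a solution of $\Sigma$.
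\end{proof}

Hilbert's tenth problem over $\QQ$ asks for an algorithm which decides whether an integer polynomial has a rational zero.

\begin{cor}\label{cor:H10}
From a nonconstant polynomial $f\in\ZZ[t_1,\dots,t_m]$ one can compute a finite pattern $\Pi$ such that $\sigma$ lifts to $A^1_\Pi$ if and only if $f$ has a rational zero. Conversely, from a finite pattern one can compute a polynomial for which the same equivalence holds. Hence the lifting problem for finite patterns and Hilbert's tenth problem over $\QQ$ are many-one equivalent.
\end{cor}
\begin{proof}
Let $F(t_0,\dots,t_m)$ be the homogenisation of $f$. Consider the system $F=0$, $t_0\ne0$, with all residues zero. A solution gives the rational zero $(t_j/t_0)_j$ of $f$, and a rational zero of $f$ can be written in this form with even integers $t_j$. So Theorem~\ref{thm:universal} gives the first assertion.

For the converse we use an observation of J.~Robinson \cite{Rob}: a rational number $r$ lies in $\Oo$ if and only if $7r^2+2$ is a sum of three rational squares. (This follows from the three-square theorem.) Write each unknown entry in a solution of $\Pi$ as $\hat a_{iy}+2r$ or $\hat b_{yx}+2r$, with its own variable $r\in\Oo$. The existence of a solution over $\Oo$ is then equivalent to the existence of a common rational zero of finitely many integer polynomials. Take the sum of their squares, and apply Theorem~\ref{thm:main}.
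\end{proof}

\begin{example}
The equation $t^2-t-4=0$, with residue $0$, has solutions in $\RR$ and in the $2$-adic integers but none in $\QQ$. So its involution does not lift, whereas the involution for $t^2-t-2=0$ does. For the system $t_1^k+t_2^k=t_3^k$, $t_1t_2t_3\ne0$, with zero residues, the statement that $\sigma$ does not lift is equivalent to Fermat's last theorem for the exponent $k$.
\end{example}

We finish with infinite systems. Suppose that $\Sigma'$ is obtained from $\Sigma$ by omitting some conditions. In the proof of Theorem~\ref{thm:universal}, each condition has its own finite set of auxiliary variables. So the partially ordered set of $\Pi(\Sigma')$ is a lower set $U$ in that of $\Pi(\Sigma)$. The dimension group of $\Pi(\Sigma')$ is the order ideal $L(U)$, with the restricted involution, and $A_{\Pi(\Sigma')}$ is the corresponding ideal of $A_{\Pi(\Sigma)}$. We regard the order ideals of $L$ as points of the Cantor space $\{0,1\}^L$.

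\begin{cor}\label{cor:Borel}
\begin{itemize}
\item[(1)] There are an AF algebra $A$, an involution $\sigma$ of its scaled dimension group, and an increasing sequence of ideals with dense union, such that $\sigma$ restricts to an involution which lifts on each of these ideals, but $\sigma$ does not lift to $A$.
\item[(2)] There are a stable AF algebra and an involution $\sigma$ of its dimension group $L$ which preserves every order ideal, such that the set of order ideals on which $\sigma$ lifts is not a Borel subset of $\{0,1\}^L$.
\end{itemize}
\end{cor}
\begin{proof}
List the elements of $2\Oo$ without repetition as $r_0,r_1,\dots$. All residues below are zero, and we clear denominators in the conditions.

For~(1), take one variable $t$ and the conditions $t\ne r_k$ for $k\in\NN$. The first $k$ conditions have a solution for every $k$, but the whole system has none.

For~(2), take variables $t_0,t_1,\dots$. For each nonempty finite sequence $\nu=(\nu_0,\dots,\nu_k)$ in $\NN$, impose the condition
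\[
\textstyle\sum_{j=0}^k(t_j-r_{\nu_j})^2\ne0 .
\]
Let $L$ be the dimension group of this system. For a nonempty tree $\mathcal T$ on $\NN$, retain only the conditions with $\nu\notin\mathcal T$, and let $L(\mathcal T)$ be the resulting order ideal. The solutions of the subsystem are the sequences $(r_{\mu_j})_j$ for which $\mu$ is an infinite branch of $\mathcal T$. By Theorem~\ref{thm:universal}, $\sigma$ lifts on $L(\mathcal T)$ if and only if $\mathcal T$ has an infinite branch.

The map $\mathcal T\mapsto L(\mathcal T)$ is continuous, because whether a given element of $L$ lies in $L(\mathcal T)$ depends on only finitely many $\nu$. The set of trees with an infinite branch is complete analytic, and hence is not Borel \cite[Theorem~27.1]{Kec}. So neither is the set of order ideals on which $\sigma$ lifts.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Barlak and G. Szab\'o, \emph{Rokhlin actions of finite groups on UHF-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017), 833--859.

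\bibitem{BKP} D. J. Benson, A. Kumjian and N. C. Phillips, \emph{Symmetries of Kirchberg algebras}, Canad. Math. Bull. \textbf{46} (2003), 509--528.

\bibitem{Bl2} B. Blackadar, \emph{Symmetries of the CAR algebra}, Ann. of Math. \textbf{131} (1990), 589--623.

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, second edition, Cambridge University Press, 1998.

\bibitem{BDR} B. Blackadar, M. D\u{a}d\u{a}rlat and M. R\o rdam, \emph{The real rank of inductive limit $C^*$-algebras}, Math. Scand. \textbf{69} (1991), 211--216.

\bibitem{Br} L. G. Brown, \emph{Extensions of AF algebras: the projection lifting problem}, Proc. Sympos. Pure Math. \textbf{38}, Part~1 (1982), 175--176.

\bibitem{CGSTW} J. R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $^*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{EHS} E. G. Effros, D. E. Handelman and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980), 385--407.

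\bibitem{Ell} G. A. Elliott, \emph{On the classification of inductive limits of sequences of semisimple finite-dimensional algebras}, J. Algebra \textbf{38} (1976), 29--44.

\bibitem{EG} G. A. Elliott and G. Gong, \emph{On the classification of $C^*$-algebras of real rank zero, II}, Ann. of Math. \textbf{144} (1996), 497--610.

\bibitem{Goo} K. R. Goodearl, \emph{Notes on a class of simple $C^*$-algebras with real rank zero}, Publ. Mat. \textbf{36} (1992), 637--654.

\bibitem{Kat} T. Katsura, \emph{A construction of actions on Kirchberg algebras which induce given actions on their $K$-groups}, J. Reine Angew. Math. \textbf{617} (2008), 27--65.

\bibitem{Kec} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Mn} N. E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988, 527--543.

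\bibitem{PRRS} D. Pask, I. Raeburn, M. R\o rdam and A. Sims, \emph{Rank-two graphs whose $C^*$-algebras are direct limits of circle algebras}, J. Funct. Anal. \textbf{239} (2006), 137--178.

\bibitem{Rob} J. Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949), 98--114.

\bibitem{Sp} J. Spielberg, \emph{Non-cyclotomic presentations of modules and prime-order automorphisms of Kirchberg algebras}, J. Reine Angew. Math. \textbf{613} (2007), 211--230.

\bibitem{St} B. Sturmfels, \emph{On the decidability of Diophantine problems in combinatorial geometry}, Bull. Amer. Math. Soc. \textbf{17} (1987), 121--124.

\bibitem{Zh1} Y. Zhang, \emph{On a lifting question of Blackadar}, Ann. Funct. Anal. \textbf{9} (2018), 485--499.

\bibitem{Zh2} Y. Zhang, \emph{Symmetries of simple A$\TT$-algebras}, J. Noncommut. Geom. (2023), doi:10.4171/JNCG/492.

\end{thebibliography}

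\end{document}
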